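\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Piecewise smooth elastic media from local data]{Uniqueness and Lipschitz stability for piecewise smooth elastic media from local data at one frequency}
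\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that time-harmonic Cauchy data on an arbitrary open part of the boundary, at any one positive frequency, determine piecewise smooth Lam\'e parameters and density in every dimension $n\geq3$. The interfaces are unknown and only Lipschitz. On finite-dimensional families of such media we obtain Lipschitz stability from finitely many measurements.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the recovery of an isotropic elastic body from time-harmonic measurements on a part of its surface. The body occupies a bounded Lipschitz domain $\Omega\subset\R^n$, $n\geq3$. At frequency $\omega$ its displacement solves
\begin{equation}\label{system}
\begin{cases}
\dv(\mathbb{C}\hat\nabla u)+\rho\omega^2u=0&\text{in }\Omega,\\
u=f&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\hat\nabla u=\frac12(\nabla u+(\nabla u)^T)$ and $\mathbb{C}\hat\nabla u=\lambda(\dv u)I+2\mu\hat\nabla u$. The datum $f$ is supported in an open set $\Sigma\subset\partial\Omega$, and the traction $(\mathbb{C}\hat\nabla u)\nu$ is observed on the same set. The inverse problem is to find the Lam\'e parameters $\lambda,\mu$ and the density $\rho$.

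Beretta, de Hoop, Francini, Vessella and Zhai \cite{BdHFVZ} proved uniqueness and Lipschitz stability for $n=3$ when the parameters are constant on the pieces of a known partition, and when $\Sigma$ and the interfaces have flat parts. Their work builds on \cite{AV} and on the static results \cite{BFV,BFMRV}, the second of which allows curved interfaces. For piecewise homogeneous anisotropic bodies we refer to \cite{CHN,Ca}, and for stability under sign conditions to \cite{EHMR,MN}. Piecewise analytic media were treated in \cite{dHNZ} with time-domain data.

For smooth parameters in dimension three, the static problem was first solved for $\mu$ close to a constant \cite{NU,ER}. This restriction was removed recently by OpenAI \cite{OAe} and by Diao and Durdiev \cite{DD}. Diao, Dong, Durdiev and Zhou \cite{DDDZ} then recovered $\lambda,\mu\in C^{16}$ and $\rho\in C^{15}$ at one nonresonant frequency. These three theorems need data on the whole boundary, and they exclude jumps. The results with local data that we know of impose some structure on the Lam\'e parameters, such as constant $\mu$ \cite{IUY}, or concern the density alone \cite{JWY}.

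In seismology only a small part of the boundary is accessible, and the medium varies between discontinuities whose positions are unknown. We prove uniqueness in this situation (Theorem \ref{uniq}). Compared with \cite{BdHFVZ}, the parameters are arbitrary smooth functions on each piece, the partition is unknown, no surface has to be flat, and all frequencies $\omega>0$ and dimensions $n\geq3$ are allowed. Lipschitz stability holds on every finite-dimensional family subordinate to a partition (Theorem \ref{stab}). Both statements follow from the completeness of products of solutions (Theorem \ref{complete}).

The analytic part of the proof has the same plan as OpenAI's work on the anisotropic Calder\'on problem with data on one patch \cite{OAp}; see also \cite{OAc,CJLT}. A mixed Green kernel is continued towards the diagonal, and is then estimated on shrinking spheres by comparing operators that raise and lower the degree of spherical harmonics. Such comparisons also occur in tensor tomography \cite{PSU}. The theorems of those papers do not cover our systems, and we do not use them. We prove instead that, for arbitrary matrix first order perturbations of the Laplacian, the continued kernel has a singularity of finite order. For elasticity the kernel then defines a differential operator, whose coefficients solve an overdetermined system of finite type. Other systems of finite type conclude the proofs in \cite{OAe,DDDZ}. To cross the interfaces we separate the two media from their difference: the media can be made smooth near a well chosen point, and the difference only has to be bounded.

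Section 2 contains the statements. In Section 3 we continue the kernel, bound its singularity, and study the overdetermined system. The theorems are proved in Section 4. Section 5 discusses two reduced problems and the limits of the results.

\section{Main result}

\subsection{Direct problem}

We put $q=\omega^2\rho$. For any bounded triple $\m=(\lambda,\mu,q)$ let
\[
L_\m u=\dv(\mathbb{C}\hat\nabla u)+qu,\qquad
\cB_\m(u,v)=\int(\mathbb{C}\hat\nabla u:\hat\nabla v-q\,u\cdot v)\,dx .
\]
Both are linear in $\m$. Displacements are complex valued, and the products $\cdot$ and $:$ are bilinear. Suppose that, for some $\alpha_0>0$,
\begin{equation}\label{convex}
\mu\geq\alpha_0,\qquad 2\mu+n\lambda\geq\alpha_0 .
\end{equation}
Then $\lambda+\mu>0$, and by Korn's inequality $L_\m:H^1_0(\Omega)\to H^{-1}(\Omega)$ is Fredholm of index zero.

Let $H^{1/2}_{co}(\Sigma)$ consist of the elements of $H^{1/2}(\partial\Omega)$ supported in $\Sigma$, and set
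\[
\cS^\Sigma_\m=\{u\in H^1(\Omega)\mid L_\m u=0,\ u|_{\partial\Omega}\in H^{1/2}_{co}(\Sigma)\}.
\]
The traction of $u\in\cS^\Sigma_\m$ on $\Sigma$ is the functional $g\mapsto\cB_\m(u,v)$ on $H^{1/2}_{co}(\Sigma)$, where $v\in H^1(\Omega)$ has trace $g$. The local Cauchy data are
\[
\mathcal{C}^\Sigma_\m=\{(u|_{\partial\Omega},(\mathbb{C}\hat\nabla u)\nu|_\Sigma)\mid u\in\cS^\Sigma_\m\}.
\]
When $L_\m$ is invertible, this set is the graph of the local Dirichlet-to-Neumann map $\Lambda^\Sigma_\m$. We write $\|\cdot\|_\star$ for the norm of operators from $H^{1/2}_{co}(\Sigma)$ to its dual.

\subsection{Notation and definitions}

An open set is of Lipschitz class with constants $r_0,L_0$ if, in a cylinder of radius $r_0$ and half-height $L_0r_0$ about each boundary point, it is one side of the graph of an $L_0$-Lipschitz function.

\begin{definition}
A partition of $\Omega$ is a finite family of disjoint nonempty open sets $D_1,\dots,D_N\subset\Omega$ of Lipschitz class with $\bar\Omega=\bigcup\bar D_k$. A function is piecewise smooth on this partition if it agrees on each $D_k$ with an element of $C^\infty(\R^n)$.
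\end{definition}

For $\cO\subset\R^n\times\R^n$ we write $\cO^{\neq}=\{(x,y)\in\cO\mid x\neq y\}$. The letter $C$ denotes constants that may change from line to line.

\subsection{Main assumptions}

\begin{assumption}\label{A1}
$\Omega\subset\R^n$, $n\geq3$, is a bounded connected open set of Lipschitz class, and $\Sigma\subset\partial\Omega$ is relatively open and nonempty.
\end{assumption}

\begin{assumption}\label{A2}
Each of the triples $\m^1,\m^2$ is real, satisfies \eqref{convex}, and is piecewise smooth on some partition. The two partitions may differ.
\end{assumption}

The last assumption is used only for stability. Its second inequality follows from coercivity in the frequency range of \cite{BdHFVZ}.

\begin{assumption}\label{A3}
For $j=1,2$ and all $u\in H^1_0(\Omega)$,
\[
\|\m^j\|_{L^\infty(\Omega)}\leq E,\qquad \|u\|_{H^1(\Omega)}\leq E\|L_{\m^j}u\|_{H^{-1}(\Omega)} .
\]
\end{assumption}

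\subsection{Statement of the main result}

\begin{theorem}\label{uniq}
Under Assumptions \ref{A1} and \ref{A2}, if $\mathcal{C}^\Sigma_{\m^1}=\mathcal{C}^\Sigma_{\m^2}$, then $\m^1=\m^2$ almost everywhere. Thus the local Cauchy data at any one frequency $\omega>0$ determine $\lambda$, $\mu$ and $\rho$.
\end{theorem}

Fix unit vectors $f_1,f_2,\dots$ with dense span in $H^{1/2}_{co}(\Sigma)$.

\begin{theorem}\label{stab}
Let Assumptions \ref{A1}--\ref{A3} hold, together with one of the following.
\begin{enumerate}[(a)]
\item $\m^1,\m^2$ lie in a finite-dimensional space $\mathcal{V}$ of triples that are piecewise smooth on a fixed partition.
\item $\m^1,\m^2$ are piecewise polynomial of degree at most $d_0$ on a common partition into at most $N$ sets of Lipschitz class with constants $r_0,L_0$.
\end{enumerate}
Then
\[
\|\m^1-\m^2\|_{L^\infty(\Omega)}
\leq C\max_{a,b\leq M}|\langle(\Lambda^\Sigma_{\m^1}-\Lambda^\Sigma_{\m^2})f_a,f_b\rangle|
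\leq C\|\Lambda^\Sigma_{\m^1}-\Lambda^\Sigma_{\m^2}\|_\star .
\]
Here $C$ and $M$ depend only on $\Omega,\Sigma,(f_a),\alpha_0,E$, and on $\mathcal{V}$ in case (a) or on $d_0,N,r_0,L_0$ in case (b).
\end{theorem}

The media of \cite{BdHFVZ} belong to case (b) with $n=3$ and $d_0=0$.

\begin{theorem}\label{complete}
Under Assumptions \ref{A1} and \ref{A2}, let $\h\in L^\infty(\Omega)^3$ satisfy
\[
\cB_\h(u_1,u_2)=0\quad\text{for all }u_1\in\cS^\Sigma_{\m^1},\ u_2\in\cS^\Sigma_{\m^2}.
\]
Then $\h=0$.
\end{theorem}

\section{Preliminary results}

We abbreviate $L_j=L_{\m^j}$. Let $u_j\in\cS^\Sigma_{\m^j}$ have trace $g_j$ and traction $t_j$. The symmetry of the forms gives Alessandrini's identity
\begin{equation}\label{ales}
\cB_{\m^1-\m^2}(u_1,u_2)=\langle t_1,g_2\rangle-\langle t_2,g_1\rangle .
\end{equation}
Applied to two solutions in the same medium, it shows that the right side vanishes if $(g_1,t_1)\in\mathcal{C}^\Sigma_{\m^2}$. It also shows that the right side equals $\langle(\Lambda^\Sigma_{\m^1}-\Lambda^\Sigma_{\m^2})g_1,g_2\rangle$ when these maps exist.

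\subsection{Unique continuation and systems of Laplace type}

An operator is of \emph{Laplace type} if it has the form $\cL=\Delta+\sum A_j\partial_j+A_0$ with square matrices $A_j$ of class $C^3$. Its $L^2_{loc}$ solutions are $C^4$ and obey the usual interior estimates. They have the unique continuation property: on a connected set, a solution that vanishes on a nonempty open subset is zero.

A smooth real function $\alpha$ is a \emph{Carleman weight} at $x_0$ if $\nabla\alpha(x_0)\neq0$ and the Hessian of $\alpha$ at $x_0$ has positive trace on every two-dimensional plane containing $\nabla\alpha(x_0)$. The condition is open. It is unchanged if one uses the covariant Hessian of a metric $e^{2\Phi}|dx|^2$, since the additional terms have trace zero on these planes. For such a weight, on a small ball $B$ about $x_0$ and for large $\tau$,
\begin{equation}\label{carleman}
\tau^{3/2}\|e^{\tau\alpha}w\|_{L^2}+\tau^{1/2}\|e^{\tau\alpha}\nabla w\|_{L^2}\leq C\|e^{\tau\alpha}\cL w\|_{L^2},\qquad w\in H^2_0(B).
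\end{equation}
For $\Delta$ this is \cite[Theorem 8.3.1]{Ho}, and the lower order terms are absorbed.

We recall a reduction that goes back to Weck \cite{We}. Let $\m$ be smooth and put
\[
Ju=(u,\dv u),\qquad
Rf=\Big(\frac f\mu,\ \frac{\dv f-2\mu^{-1}\nabla\mu\cdot f}{\lambda+2\mu}\Big).
\]
Up to terms of order at most one in $Ju$, we have $L_\m u=\mu\Delta u$ and $\dv L_\m u=(\lambda+2\mu)\Delta\dv u+2\nabla\mu\cdot\Delta u$. Hence there is an operator $\cL_\m$ of Laplace type, with smooth coefficients, such that
\begin{equation}\label{reduction}
\cL_\m J=RL_\m .
\end{equation}
In particular $L_\m$ has the unique continuation property.

\subsection{The augmented domain and the interfaces}

Choose a ball $B^0$ centered on $\Sigma$ with $\bar B^0\cap\partial\Omega\subset\Sigma$. Set $\Omega_0=\Omega\cup B^0$ and $D_0=B^0\setminus\bar\Omega$. We add $D_0$ to both partitions, and on $D_0$ we put $\m^1=\m^2=(1,1,i)$ and $\h=0$. The imaginary value of $q$ will remove the eigenfrequencies. Near each of its boundary points in $\Omega_0$, every piece is one side of a Lipschitz graph.

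\begin{lemma}\label{interface}
Let $W\subsetneq\Omega_0$ be open and nonempty. There is $p'\in\partial W\cap\Omega_0$ such that each of the two partitions has a piece whose closure contains $p'$ and almost all points of $\Omega_0\setminus W$ near $p'$.
\end{lemma}

\begin{proof}
The set $\Gamma=\partial W\cap\Omega_0$ is nonempty. Choose $p'\in\Gamma$ lying in the closures of the least number of pieces, counted over both partitions. Nearby points of $\Gamma$ then lie in exactly the same closures as $p'$.

Fix one partition. If only one closure contains $p'$, it contains a neighborhood of $p'$. Otherwise $\Gamma\subset\partial D$ near $p'$ for every piece $D$ with $p'\in\bar D$. In a small cylinder $Q$ adapted to $\partial D$, the sets $Q\cap D$ and $Q\setminus\bar D$ are connected and miss $\Gamma$. One of them meets $W$ and is therefore contained in $W$. If $Q\setminus\bar D\subset W$ for some $D$, that piece has the required property. If $Q\cap D\subset W$ for all such $D$, then $\Omega_0\setminus W$ is a null set near $p'$, and any of them will do.
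\end{proof}

Let $\m^j_*$ be the smooth triple that represents $\m^j$ on the piece just found. Let $0\leq\chi\leq1$ be a cutoff with small support, equal to one near $p'$. The triple
\begin{equation}\label{modify}
\chi\m^j_*+(1-\chi)\m^j
\end{equation}
is smooth near $p'$ and equals $\m^j$ almost everywhere outside $W$. It is piecewise smooth on the same partition and satisfies \eqref{convex} with some positive constant. Moreover $\operatorname{Im}q\geq0$, with strict inequality on a nonempty open set.

\begin{lemma}\label{invert}
For the extended triples, and for their modifications \eqref{modify}, the operator $L_j:H^1_0(\Omega_0)\to H^{-1}(\Omega_0)$ has a bounded symmetric inverse $G_j$.
\end{lemma}

\begin{proof}
The operator is symmetric and Fredholm of index zero. If $L_ju=0$, then $\int\operatorname{Im}q\,|u|^2=0$, so the largest open set $W$ on which $u$ vanishes is nonempty. Suppose $W\neq\Omega_0$. A change of coefficients in $W$ does not affect the equation for $u$. By Lemma \ref{interface} we may thus make them smooth near some $p'\in\partial W\cap\Omega_0$. Unique continuation gives $u=0$ near $p'$, a contradiction.
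\end{proof}

\subsection{Continuation of singular solutions}

Let $\cL$ and $\cM$ be operators of Laplace type in the variables $x$ and $y$, possibly of different sizes. We consider matrix valued functions $K(x,y)$. Operators in $x$ act on the first index and operators in $y$ on the second, so they commute. As in \cite{OAp}, we call $K$ a \emph{product solution} if $\cL K=\cM K=0$. Since $\cL+\cM$ is of Laplace type in $\R^{2n}$, product solutions have interior estimates and unique continuation.

We say that $K$ has \emph{finite order on} an open set $W\subset\R^n$ if, for each compact subset of $W$, there are $C,m$ such that $|K(x,y)|\leq C|x-y|^{-m}$ for all $x\neq y$ in that subset.

\begin{theorem}\label{kernel}
Let $B_*$ be an open ball, $U$ an open neighborhood of a point $p\in\partial B_*$, and $W=U\cap B_*$. Let $\cL,\cM$ be of Laplace type in $U$. Suppose that $K$ is a product solution on
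\[
\cX=\big((W\times U)\cup(U\times W)\big)^{\neq}
\]
and has finite order on $W$. Then, for a ball $B$ centered at $p$, the restriction of $K$ to $\cX\cap(B\times B)$ extends to a product solution on $(B\times B)^{\neq}$ that has finite order on $B$.
\end{theorem}

We construct the extension here and prove the bound in the next subsection. Up to a positive factor, Kelvin transforms and similarities preserve operators of Laplace type. After inversion in $\partial B_*$ we may therefore assume that $U$ is a small ball about $p$, and that
\[
p=e_n,\qquad W=U\setminus F,\qquad F=\{|x|\leq1\}.
\]
We write $B_r$ for the ball of radius $r$ about $p$. We use the strictly convex function
\begin{equation}\label{psi}
\psi(y)=|y+e_n|^2-4,\qquad\text{with }\psi(p)=0\text{ and }\psi(y)\leq-|y-p|^2\text{ on }F.
\end{equation}

A real function $\varphi$, smooth near $z_0=(x_0,y_0)$, is \emph{separating} at $z_0$ if there are $c_0>0$ and Carleman weights $\alpha$ at $x_0$ and $\beta$ at $y_0$, with $\alpha(x_0)=\beta(y_0)=0$, such that
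\begin{equation}\label{separating}
\varphi(z)-\varphi(z_0)\geq\alpha(x)+\beta(y)+c_0|z-z_0|^2\quad\text{for }z=(x,y)\text{ near }z_0.
\end{equation}
In that case both $\nabla_x\varphi$ and $\nabla_y\varphi$ are nonzero at $z_0$.

\begin{lemma}\label{localext}
Let $\varphi$ be separating at $z_0$, and let $K$ be a product solution on $\{\varphi>\varphi(z_0)\}$ near $z_0$. On a small ball $\cU$ about $z_0$ there is a product solution that equals $K$ on $\cU\cap\{\varphi>\varphi(z_0)\}$.
\end{lemma}

\begin{proof}
Assume $\varphi(z_0)=0$. We work on a product $B'\times B''$ of small balls where \eqref{carleman} and \eqref{separating} hold. Take $\theta\in C_c^\infty(B'\times B'')$ equal to one near $z_0$, and $c>0$ with $c_0|z-z_0|^2\geq2c$ on $\supp\nabla\theta$. Choose $\cU$ so small that $\theta=1$ and $\alpha+\beta>-c/2$ on it, and that $\cU\cap\{\varphi>0\}$ is connected. Choose $\eta\in(0,c)$ such that $\alpha+\beta>\eta$ somewhere in $\cU$.

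Let $k=\chi(\varphi)K$, where $\chi$ is smooth, zero below $\eta/2$ and one above $\eta$. The functions $F_1=\theta\cL k$ and $F_2=\theta\cM k$ are supported in $\{\varphi\leq\eta\}$, and
\[
e:=\cM F_1-\cL F_2=[\cM,\theta]\cL k-[\cL,\theta]\cM k
\]
is supported in $\{\alpha+\beta\leq-c\}$. With $\|v\|_\tau=\|e^{\tau(\alpha+\beta)}v\|_{L^2(B'\times B'')}$ we thus have
\[
\|F_1\|_\tau\leq Ce^{\eta\tau},\qquad\|e\|_\tau\leq Ce^{-c\tau}.
\]

By \eqref{carleman}, $\cL$ is injective on $H^2_0(B')$ and has closed range. Let $\pi_\tau$ be the orthogonal projection of $L^2(B',e^{2\tau\alpha}dx)$ onto the orthogonal complement of that range. For each $y$ write
\[
F_1=\cL w_\tau+g_\tau,\qquad g_\tau=\pi_\tau F_1,\quad w_\tau(\cdot,y)\in H^2_0(B').
\]
Both terms are $C^2$ and compactly supported in $y$. Since $\cM$ commutes with $\pi_\tau$, and $\pi_\tau\cL F_2=0$, we get
\[
\cM g_\tau=\pi_\tau e,\qquad
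\cL(\cM w_\tau-F_2)=e-\pi_\tau e,\qquad
\cL(w_{\tau+1}-w_\tau)=g_\tau-g_{\tau+1}.
\]
Apply \eqref{carleman} in $y$ to the first equation, and then in $x$ to the other two and to $\cL w_\tau=F_1-\pi_\tau F_1$. This gives
\[
\|g_\tau\|_\tau+\|\cM w_\tau-F_2\|_\tau+\|w_{\tau+1}-w_\tau\|_\tau\leq Ce^{-c\tau},\qquad
\|w_\tau\|_\tau\leq Ce^{\eta\tau}.
\]
As $\tau\to\infty$ through the integers, $w_\tau$ therefore converges in $L^2(\cU)$. Its limit satisfies $\cL w=F_1$ and $\cM w=F_2$, and vanishes where $\alpha+\beta>\eta$. Thus $k-w$ is a product solution on $\cU$. It equals $K$ where $\alpha+\beta>\eta$, and hence on $\cU\cap\{\varphi>0\}$.
\end{proof}

\begin{lemma}\label{sweep}
Let $\cO\subset\R^{2n}$ be open, let $\varphi>0$ be smooth on $\cO$, and let $\cF=F'\times F''$ be a product of closed balls. Suppose that $\varphi$ is separating at all points of $\cO\cap\cF$, and that $\{z\in\cO\cap\cF\mid\varphi(z)\geq t\}$ is compact for every $t>0$. Then every product solution on $\cO\setminus\cF$ extends to $\cO$.
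\end{lemma}

\begin{proof}
Put $\cO_t=(\cO\setminus\cF)\cup\{\varphi>t\}$. Each component of $\cO_t$ meets $\cO\setminus\cF$, since otherwise $\varphi$ would attain a maximum in it, at a point of $\cF$. Extensions to $\cO_t$ are therefore unique. For large $t$ we have $\cO_t=\cO\setminus\cF$. Hence there is a least $t\geq0$ for which an extension $K$ to $\cO_t$ exists. Suppose $t>0$.

For $z\in\cF$ with $\varphi(z)=t$, Lemma \ref{localext} gives a product solution $K_z$ on a small ball $\cU_z$, equal to $K$ where $\varphi>t$. Each of the sets $\cU_z\cap\{x\notin F'\}$ and $\cU_z\cap\{y\notin F''\}$ is either empty or one side of a hypersurface through $z$ transversal to $\{\varphi=t\}$. In the second case it is connected and meets $\{\varphi>t\}$. So $K_z=K$ on all of $\cU_z\cap\cO_t$.

Shrink every $\cU_z$ by the factor $3$. If two of the smaller balls meet, one of their centers lies in both original balls. The two solutions equal $K$ on a nonempty open set near that center, so they agree on the intersection of the balls. The $K_z$ thus fit together. By compactness they extend $K$ to $\cO_{t'}$ for some $t'<t$, a contradiction.
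\end{proof}

\begin{proof}[Construction of the extension in Theorem \ref{kernel}]
Fix a small $\varepsilon$ with $\bar B_{6\varepsilon}\subset U$.

\emph{Step 1: one variable in a shell.} Let $X=B_{6\varepsilon}\setminus\bar B_{2\varepsilon}$ and
\[
a(x)=(|x-p|-2\varepsilon)(6\varepsilon-|x-p|)e^{x_1}.
\]
The critical points of $a$ in $\bar X$ lie on the line $p+\R e_1$, which misses $\bar X\cap F$. For large $\kappa$, the function $\alpha=c(e^{\kappa a}-1)$ is therefore a Carleman weight at each point of $\bar X\cap F$. It is positive in $X$ and zero on $\partial X$. We take $c>0$ so small that $\alpha<\varepsilon^2$.

The function $\varphi=\alpha(x)+\psi(y)$ is separating on $(X\times B_\varepsilon)\cap(F\times F)$. By \eqref{psi} it is nonpositive on $\partial(X\times B_\varepsilon)\cap(F\times F)$. Lemma \ref{sweep}, with $\cF=F\times F$, extends $K$ to the part of $X\times B_\varepsilon$ where $\varphi>0$. This part contains $X'\times B_{\sqrt\delta}$, where $X'=B_{5\varepsilon}\setminus\bar B_{4\varepsilon}$ and $0<\delta<\varepsilon^2$ is small. In the same way we extend $K$ to $B_{\sqrt\delta}\times X'$. These two products are disjoint, and we add them to the domain $\cX$ of $K$.

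\emph{Step 2: a separating distance function.} For $s>0$ let $\Phi=e^{s(\psi+\delta)}$ and $g=e^{2\Phi}|dx|^2$. This metric is complete on $\R^n$. Since $\Phi$ is strictly convex, its sectional curvature on a plane $P$ is
\[
-e^{-2\Phi}\big(\operatorname{tr}_P\nabla^2\Phi+|\nabla\Phi|^2-|\nabla_P\Phi|^2\big)<0.
\]
By the Cartan--Hadamard theorem, the distance $d_g$ is smooth off the diagonal.

Let $x_0\neq y_0$. Use normal coordinates $v$ at $x_0$ and $w$ at $y_0$, whose first axes point along the joining geodesic, away from the other endpoint. By the second variation formula, the Hessian of $d_g$ at $(x_0,y_0)$ is the index form of the normal Jacobi field with end values $v^\perp,w^\perp$. In negative curvature this form is positive definite in $(v^\perp,w^\perp)$. So, for some $c>0$,
\[
d_g-d_g(x_0,y_0)\geq v_1+w_1+3c(|v^\perp|^2+|w^\perp|^2)-C(|v|^3+|w|^3).
\]
Now $\alpha=v_1-cv_1^2+2c|v^\perp|^2$ is a Carleman weight at $x_0$, and the same expression in $w$ defines one at $y_0$. They satisfy \eqref{separating}. Thus $d_g$ is separating at every point off the diagonal.

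\emph{Step 3: approaching the diagonal.} Take
\[
\varphi=d_g-30\varepsilon,\qquad
\cO=(B_{5\varepsilon}\times B_{5\varepsilon})\cap\{\varphi>0\},\qquad
\cF=\bar B_{4\varepsilon}\times\bar B_{4\varepsilon}.
\]
We check that $K$ is defined on $\cO\setminus\cF$. Let $(x,y)$ lie in this set, say with $x\in X'$. We may assume $x,y\in F$, so that $\psi(x)<-\delta$. If also $\psi(y)\leq-\delta$, then $\Phi\leq1$ on the segment $[x,y]$, and $d_g(x,y)<30\varepsilon$. Hence $\psi(y)>-\delta$, and $y\in B_{\sqrt\delta}$ by \eqref{psi}, as required. Lemma \ref{sweep} now extends $K$ from $\cO\setminus\cF$ to $\cO$.

Fix a ball $B\subset B_{\sqrt\delta}$ about $p$ such that $\psi>-\delta/2$ on the ball of twice the radius. For any small $r>0$ and all sufficiently large $s$, the set $\cO$ contains
\[
\{(x,y)\in B_{5\varepsilon}\times B\mid|x-y|>r\}.
\]
For fixed $y$, the slice of this set is connected and contains $X'$, where the values do not depend on $s$. The extensions therefore agree, and define a product solution on $(B_{5\varepsilon}\times B)^{\neq}$. By unique continuation in $x$, it equals the original $K$ for $y\in W$. By unique continuation in $y$, it then does so for $x\in W$.
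\end{proof}

\subsection{The order of the singularity}

\subsubsection{Spherical harmonics}

Let $\Sp=\{\xi\in\R^n\mid|\xi|=1\}$. Let $\mathcal{H}_\ell$ be the space of homogeneous harmonic polynomials of degree $\ell$, identified with their restrictions to $\Sp$. On $\mathcal{H}_\ell$ we define
\[
\sD=d:=\ell+\tfrac{n-2}2,\qquad \sD_-=\ell,\qquad \sD_+=\ell+n-2 .
\]
We use the inner product $(a,a')=\int_\Sp(\sD a)\overline{a'}$. The norm $|a|_t=(\sD^{2t}a,a)^{1/2}$ is equivalent to that of $H^{t+1/2}(\Sp)$. Scalar operators act on matrices entry by entry.

The decaying harmonic extension of $a\in\mathcal{H}_\ell$ to $|\xi|>1$ is $|\xi|^{-2d}a$. The action of $-\partial_{\xi_j}$ on such extensions is given by
\[
P_ja=2d\,\xi_ja-|\xi|^2\partial_{\xi_j}a\in\mathcal{H}_{\ell+1}.
\]
Hence the $P_j$ commute, $\sum P_j^2=0$, and $\sD P_j=P_j(\sD+1)$. On $\Sp$ we have the orthogonal decomposition $2d\,\xi_ja=P_ja+\partial_{\xi_j}a$. Together with $\int_\Sp|\nabla a|^2=2d\ell\int_\Sp|a|^2$, it gives
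\begin{equation}\label{Pnorm}
P_j^*=\partial_{\xi_j},\qquad
2|a|_1^2\leq\sum_j|P_ja|_0^2=(d+1)(4d-2\ell)|a|_0^2\leq C|a|_1^2 .
\end{equation}
Direct differentiation yields
\begin{equation}\label{Pcomm}
[P_j^*,P_k]=2\delta_{jk}\sD+2(\xi_k\partial_{\xi_j}-\xi_j\partial_{\xi_k}).
\end{equation}
Put $Q(v)=\sum_{j,k}([P_j^*,P_k]v_j,v_k)$. For $v\in\mathcal{H}_\ell^n$ the same decomposition shows that
\[
Q(v)=\int_\Sp\Big(2d^2|v|^2+|\dv v|^2-\sum_{j,k}\partial_{\xi_k}v_j\,\overline{\partial_{\xi_j}v_k}\Big).
\]
The integral of the last sum has modulus at most $2d\ell\int_\Sp|v|^2$. Summing over $\ell$, we obtain
\begin{equation}\label{Qpos}
0\leq Q(v)\leq C|v|_{1/2}^2 .
\end{equation}

\subsubsection{A weighted estimate}

For $t\leq0$ and large $s$ put
\[
\Psi(y)=s(\psi(y)-t)+6\log s,\qquad r(y)=e^{-\Psi(y)}.
\]
On $\{\psi>t\}$ we have $r\leq s^{-6}$. We write $\partial_j=\partial_{y_j}$ and $\Psi_j=\partial_j\Psi$. On functions $a(y,\xi)$, $\xi\in\Sp$, we define
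\[
Z_j=\partial_j-\Psi_j\sD_++e^\Psi P_j,\qquad \|a\|_\sigma^2=\int|a(y,\cdot)|_\sigma^2\,dy .
\]

\begin{proposition}\label{weighted}
There are $C,s_*$, depending only on $n$, such that for $s\geq s_*$ and all smooth $a$ with compact $y$-support in $B_1\cap\{\psi>t\}$,
\begin{equation}\label{west}
\sqrt s\,\big(\|e^\Psi a\|_1+\|\nabla_ya\|_0\big)\leq C\Big\|\sum_jZ_j^2a\Big\|_0 .
\end{equation}
\end{proposition}

By density, smoothness may be replaced by $\|\partial_y^\gamma a\|_{2-|\gamma|}<\infty$ for $|\gamma|\leq2$.

\begin{proof}
We may assume that $a$ contains finitely many harmonics. Put $b=e^\Psi a$, $X_j=\partial_j-\Psi_j\sD_+$ and $Y_j=X_j-\Psi_j$. Since $X_j$ commutes with $e^\Psi P_k$, we have
\[
\sum Z_j^2=\sA+2\sB,\qquad \sA=\sum X_j^2,\qquad \sB=\sum X_jP_je^\Psi=\sum P_jY_je^\Psi .
\]
We compare $\sB$ with $\tilde\sB=\sum P_j^*Y_j^*e^\Psi$, and set $\mathcal{G}=\|\sB a\|_0^2-\|\tilde\sB a\|_0^2$.

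The quantity $\mathcal{G}$ is a sum over the degrees $\ell$ of $b$. In degree $\ell$ we can regard $Y_j$ as the scalar operator $\partial_j-\kappa\Psi_j$, with $\kappa=\ell+n-1\geq d$. Then $[Y_j^*,Y_k]=2\kappa\,\partial_j\partial_k\Psi=4\kappa s\,\delta_{jk}$, and
\[
\sum_{j,k}\big(P_j^*P_kY_j^*Y_k-P_kP_j^*Y_kY_j^*\big)
=\sum_{j,k}Y_k[P_j^*,P_k]Y_j^*+4\kappa s\sum_jP_j^*P_j .
\]
By \eqref{Pnorm},
\[
\mathcal{G}\geq\int Q(Y^*b)\,dy+8s\|b\|_{3/2}^2 .
\]
The second term of \eqref{Pcomm} is antisymmetric in $j,k$. Integration by parts therefore gives $\int Q(\nabla_yb)\,dy=2\|\nabla_yb\|_{1/2}^2$. Since $\nabla_yb=-Y^*b-\kappa b\nabla\Psi$ and $|\nabla\Psi|\leq Cs$, it follows from \eqref{Qpos} that $\|\nabla_yb\|_{1/2}^2\leq\int Q(Y^*b)\,dy+Cs^2\|b\|_{3/2}^2$. Consequently
\begin{equation}\label{gain}
s\|b\|_{3/2}^2+s^{-1}\|\nabla_yb\|_{1/2}^2\leq C\mathcal{G}.
\end{equation}

Next, $\tilde\sB^*=\sB-2e^\Psi\sum\Psi_jP_j$. Expanding the squares, we find
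\begin{gather*}
\|(\sA+2\sB)a\|_0^2-\|(\sA^*+2\tilde\sB)a\|_0^2=4\mathcal{G}+\operatorname{Re}\int(\mathcal{R}b,b)\,dy,\\
\mathcal{R}=e^{-\Psi}\Big([\sA^*,\sA]+4[\sA^*,\sB]+8e^\Psi\sum\Psi_jP_j\sA^*\Big)e^{-\Psi}.
\end{gather*}
Give degree one to each of $\partial_j,\sD,P_j$, and degree zero to functions of $y$. A commutator lowers the total degree by one. Also $[\sA^*,\sA]$ has order at most two in $y$, because $\sA^*-\sA$ has order one. Thus $\mathcal{R}$ is a finite sum of terms
\[
c(y)\,P_k^{\iota}\,\sD^i\,\partial_y^\gamma,\qquad \iota\leq1,\quad|\gamma|\leq2,\quad\iota+i+|\gamma|\leq3 .
\]
Each factor $\partial_j$ or $\Psi_j$ costs at most one power of $s$ in the coefficients. There are four such factors in $\sA^*\sA$, and three in the other products. Hence
\[
|c|+|\nabla c|\leq C(s^5e^{-2\Psi}+s^4e^{-\Psi})\leq Cs^{-2}.
\]
We integrate by parts once when $|\gamma|=2$, and use \eqref{Pnorm} and \eqref{gain}:
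\[
\Big|\int(\mathcal{R}b,b)\,dy\Big|\leq Cs^{-2}\big(\|b\|_{3/2}^2+\|\nabla_yb\|_{1/2}^2\big)\leq Cs^{-1}\mathcal{G}.
\]
For large $s$ it follows that $\mathcal{G}\leq\|\sum Z_j^2a\|_0^2$. Since $\|\nabla_ya\|_0\leq s^{-6}(\|\nabla_yb\|_0+Cs\|b\|_0)$, estimate \eqref{west} follows from \eqref{gain}.
\end{proof}

\subsubsection{The kernel on small spheres}

Choose a new small $\varepsilon$ with $\bar B_{4\varepsilon}\subset B$, and put $t_*=\varepsilon^2/8$. From now on $-t_*\leq t\leq0$, and $y\in B_{2\varepsilon}$ satisfies $\psi(y)>t$. Constants are independent of $s,t,y$, and $s$ is large. Then $e^{-Cs}\leq r\leq s^{-6}$, and $r\nabla\Psi$ is bounded together with its gradient. Set
\[
k(y,\xi)=K(y+r(y)\xi,y),\qquad k_j(y,\xi)=(\partial_{y_j}K)(y+r(y)\xi,y).
\]
By the chain rule,
\begin{equation}\label{chain}
k_j=\mathcal{Z}_jk,\qquad \mathcal{Z}_j=\partial_j-e^\Psi\partial_{\xi_j}+\Psi_j\,\xi\cdot\nabla_\xi .
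\end{equation}
Let $A_i$ be the coefficients of $\cL$, evaluated at $y+r\xi$. Both $k$ and $k_j$ solve
\begin{equation}\label{scaled}
\Delta_\xi k=-r\sum_iA_i\partial_{\xi_i}k-r^2A_0k .
\end{equation}

We extract the decaying part of the Cauchy data on $\Sp$ by
\[
\Pi k=(2\sD)^{-1}\big(\sD_-k-\partial_\nu k\big)\big|_\Sp,\qquad\partial_\nu=\xi\cdot\nabla_\xi .
\]
The operator $\Pi$ annihilates functions harmonic in the unit ball. On decaying harmonic functions in $|\xi|>1$ it is the trace.

\begin{lemma}\label{cauchy}
If $\varepsilon$ is small enough, then for $\sigma=0,1$
\begin{gather}
\sum_{|\gamma|\leq\sigma+1}\|\partial_\xi^\gamma k\|_{H^{\sigma+1/2-|\gamma|}(\Sp)}\leq C|\Pi k|_\sigma+e^{Cs},\label{cauchy1}\\
\|K(\cdot,y)\|_{L^2(r<|x-y|<\varepsilon/2)}\leq C|\Pi k|_0+e^{Cs}.\label{cauchy2}
\end{gather}
Estimate \eqref{cauchy1} also holds with $k_j$ in place of $k$.
\end{lemma}

\begin{proof}
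Let $\tilde k=\chi(r\xi/\varepsilon)k$, where $\chi$ is supported in the unit ball and equals one on the ball of radius $1/2$. Unlabelled norms are those of $L^2(|\xi|>1)$. Radial integration gives $\|\tilde k\|\leq(\varepsilon/r)\|\nabla\tilde k\|$. Since $n\geq3$, Hardy's inequality and the trace theorem give
\[
\|k\|_{H^1(1<|\xi|<3)}+\|k\|_{H^{1/2}(\Sp)}\leq C\|\nabla\tilde k\| .
\]
The derivatives of $K$ up to order two are bounded for $\varepsilon/2\leq|x-y|\leq\varepsilon$. So \eqref{scaled} implies $\|\Delta\tilde k\|\leq C_0r\|\nabla\tilde k\|+e^{Cs}$, with $C_0$ independent of $\varepsilon$. Green's formula reads
\[
\|\nabla\tilde k\|^2+\int_\Sp(\sD_-k)\bar k=2(\Pi k,k|_\Sp)-\int_{|\xi|>1}\Delta\tilde k\,\overline{\tilde k}.
\]
If $C_0\varepsilon\leq1/2$, we conclude that $\|\nabla\tilde k\|\leq C|\Pi k|_0+e^{Cs}$. Scaling back gives \eqref{cauchy2}.

Now let $k'=\chi(\xi/3)k$. Let $w$ be the Newtonian potential that solves $\Delta w=1_{|\xi|>1}\Delta k'$. By \eqref{scaled},
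\[
\|w\|_{H^2(|\xi|<3)}\leq C\|k\|_{H^1(1<|\xi|<3)}\leq C|\Pi k|_0+e^{Cs}.
\]
As $w$ is harmonic in the unit ball, $\Pi w=0$. Hence $k'-w$ is the decaying harmonic extension of $\Pi k$. This bounds the terms of \eqref{cauchy1} with $|\gamma|\leq1$. Second derivatives on $\Sp$ are combinations of $\Delta k$ and tangential derivatives of $\nabla k$, so \eqref{scaled} bounds the remaining terms. The same proof applies to $k_j$.
\end{proof}

\begin{lemma}\label{diffineq}
The function $a=\Pi k$ satisfies
\[
\Big|\sum_jZ_j^2a\Big|_0\leq C\big(e^\Psi|a|_1+|\nabla_ya|_0\big)+e^{Cs}.
\]
\end{lemma}

\begin{proof}
For any function $v(\xi)$ of class $C^3$ near $\Sp$,
\begin{align*}
\Pi(-\partial_{\xi_j}v)&=P_j\Pi v+(2\sD)^{-1}(\xi_j\Delta v|_\Sp),\\
\Pi(\xi\cdot\nabla v)&=-\sD_+\Pi v-(2\sD)^{-1}(\Delta v|_\Sp).
\end{align*}
Indeed, both sides depend only on $v$, $\partial_\nu v$ and $\Delta v$ on $\Sp$. The identities are immediate for harmonic polynomials, for decaying harmonics and for functions with zero Cauchy data. The general case follows by density.

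With \eqref{chain} and \eqref{scaled} we obtain $\Pi\mathcal{Z}_jk=Z_j\Pi k+\cE_jk$, where
\[
\cE_jk=-(2\sD)^{-1}\Big[(\xi_j-r\Psi_j)\Big(\sum_iA_i\partial_{\xi_i}k+rA_0k\Big)\Big|_\Sp\Big].
\]
The same formula holds for $k_j$. Let $A_j'(y)$ be the coefficients of $\cM$, and put $a_j=\Pi k_j=Z_ja+\cE_jk$. Applying $\Pi$ to the equation $\cM K=0$, we get
\begin{equation}\label{aeq}
\sum_jZ_j^2a=-\sum_j\big(Z_j\cE_jk+\cE_jk_j+A_j'a_j\big)-A_0'a .
\end{equation}

Write $H=e^\Psi|a|_1+|\nabla_ya|_0$. The multipliers in $\cE_j$, and their first $y$-derivatives, are uniformly bounded in $C^1(\Sp)$. They therefore act boundedly on $H^{\pm1/2}(\Sp)$. By \eqref{cauchy1},
\[
|\cE_jk|_1\leq C|a|_1+e^{Cs},\qquad |a_j|_0+|\cE_jk_j|_0\leq CH+e^{Cs}.
\]
In view of \eqref{Pnorm}, this controls every term of \eqref{aeq} except $\partial_j\cE_jk$. For that term,
\[
|\partial_j\cE_jk|_0\leq C\sum_{|\gamma|\leq1}\Big(\|\partial_\xi^\gamma k\|_{H^{-1/2}(\Sp)}+\|\partial_\xi^\gamma\partial_jk\|_{H^{-1/2}(\Sp)}\Big).
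\]
Substitute $\partial_jk=k_j+e^\Psi\partial_{\xi_j}k-\Psi_j\,\xi\cdot\nabla_\xi k$. Estimate \eqref{cauchy1}, used for $k_j$ with $\sigma=0$ and for $k$ with $\sigma=1$, bounds the result by $CH+e^{Cs}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{kernel}]
For $r'>0$ define the finite quantity
\[
\Theta(t,r')=1+\sup\{|K(x,y)|\mid y\in\bar B_{2\varepsilon},\ \psi(y)\geq t,\ r'\leq|x-y|\leq\varepsilon\}.
\]
By \eqref{psi}, the set $\mathcal{K}=\{\varepsilon/2\leq|y-p|\leq2\varepsilon,\ \psi(y)\geq-t_*\}$ is a compact subset of $W$. For $y\in\mathcal{K}$ and $0<|x-y|\leq\varepsilon$, the hypothesis and interior estimates bound $K$ and its derivatives up to order two by a fixed power of $|x-y|^{-1}$.

Let $\chi(y)=\chi_0(y)\chi_1(s(\psi(y)-t))$. Here $\chi_0\in C_c^\infty(B_{3\varepsilon/2})$ equals one on $B_\varepsilon$, and $\chi_1$ is smooth, zero below $1$ and one above $2$. At a point of $\supp\nabla\chi$, either $y\in\mathcal{K}$ or $1\leq s(\psi(y)-t)\leq2$. In the second case $r(y)\geq e^{-2}s^{-6}$, and we estimate the derivatives of $K$ on $|x-y|=r(y)$ using balls of radius $r(y)/4$ in $\R^{2n}$. In both cases
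\[
|a|_1+|\nabla_ya|_0\leq e^{Cs}\,\Theta(t,e^{-3}s^{-6}).
\]
Apply Proposition \ref{weighted} to $\chi a$ and use Lemma \ref{diffineq}. For large $s$, the factor $\sqrt s$ absorbs the terms containing $\chi a$, and we are left with
\[
\|\chi a\|_0\leq e^{Cs}\,\Theta(t,e^{-3}s^{-6}).
\]

By \eqref{cauchy2} and interior estimates on balls of radius $r(y)/4$, a bound of the same form holds for $|K(x,y)|$ when
\[
y\in B_{\varepsilon/2},\qquad\psi(y)\geq t+3/s,\qquad2r(y)\leq|x-y|\leq\varepsilon/4 .
\]
We already have such a bound if $\varepsilon/4\leq|x-y|\leq\varepsilon$, or if $y\in\mathcal{K}$ and $2r(y)\leq|x-y|\leq\varepsilon$. Therefore
\begin{equation}\label{iterate}
\Theta(t+\sigma,2s^{-6}e^{-s\sigma})\leq e^{Cs}\,\Theta(t,e^{-3}s^{-6}),\qquad 3/s\leq\sigma\leq t_* .
\end{equation}

Take $s_j=2^js_0$, $t_0=-t_*$ and $t_{j+1}=t_j+8/s_j$, with $s_0$ so large that all $t_j\leq-t_*/2$. Let $\Theta_j=\Theta(t_j,e^{-3}s_j^{-6})$. Since $2e^{-8}\leq2^{-6}e^{-3}$, the choice $\sigma=8/s_j$ in \eqref{iterate} gives $\Theta_{j+1}\leq e^{Cs_j}\Theta_j$. Summing the geometric series, $\Theta_j\leq e^{Cs_j}\Theta_0$. We use \eqref{iterate} once more, with $\sigma=t_*/4$:
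\[
\Theta(-t_*/4,e^{-s_jt_*/4})\leq e^{2Cs_j}\Theta_0 .
\]
As $s_{j+1}=2s_j$, this implies $\Theta(-t_*/4,r')\leq\Theta_0\,(r')^{-16C/t_*}$ for all small $r'$. The set $\{\psi>-t_*/4\}$ is a neighborhood of $p$, so the theorem follows on shrinking $B$.
\end{proof}

\subsection{An overdetermined system of finite type}

In this subsection $\m^1,\m^2$ are smooth near a point $p$ and satisfy \eqref{convex}. A differential operator is \emph{reduced} if it contains only derivatives $\partial^\gamma$ with $\gamma_n\leq1$. The coefficient of $\partial_n^2$ in $L_1$ is invertible. So every matrix differential operator with distribution coefficients is, in a unique way, a reduced operator of no higher order plus an operator of the form $\cN'L_1$. Likewise, the $m$-jet of a solution of $L_1u=0$ at $y$ is determined by its \emph{reduced jet} $(\partial^\gamma u(y))_{|\gamma|\leq m,\,\gamma_n\leq1}$.

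\begin{lemma}\label{jets}
For each $m$ there are solutions of $L_1u=0$ near $p$ whose reduced $m$-jets form a basis of the space of such jets at every point near $p$.
\end{lemma}

\begin{proof}
Let $L_1^0$ be the principal part of $L_1$, frozen at $p$. Its Cauchy problem on $\{\xi_n=0\}$ with polynomial data has a polynomial solution. This proves the claim for $L_1^0$ at the origin. In the variable $\xi=(y-p)/r$, the operator $r^2L_1$ converges smoothly to $L_1^0$ as $r\to0$. Solve its Dirichlet problem in the unit ball with the boundary values of these polynomials. The solutions converge to the polynomials in $H^1$, and hence in $C^m$ near the origin. For small $r$ their reduced jets form a basis at $p$, and so at nearby points.
\end{proof}

\begin{proposition}\label{rigid}
Suppose that near $p$
\begin{equation}\label{intertwine}
L_2\cN+L_\h=\cN'L_1,
\end{equation}
where $\h$ is bounded, $\cN,\cN'$ are differential operators with distribution coefficients, and $\cN$ is reduced. If $\h$ and $\cN$ vanish on an open set whose closure contains $p$, then they vanish near $p$.
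\end{proposition}

\begin{proof}
\emph{Step 1: the system.} Write $\cN=\sum\cN_\gamma\partial^\gamma$ and $\h=(h_\lambda,h_\mu,h_q)$. By \eqref{intertwine}, the reduced part of $L_2\cN+L_\h$ is zero. This is a linear homogeneous differential system, with smooth coefficients, for the entries of $\h$ and of the $\cN_\gamma$. Call these unknowns $c_i$.

Give $\cN_\gamma$ the weight $-|\gamma|$, give $h_\lambda,h_\mu$ the weight $0$, and give $h_q$ the weight $2$. Each derivative adds one to the weight. The equation obtained from the coefficient of $\partial^\gamma$ contains only terms of weight at most $2-|\gamma|$. The terms of exactly that weight involve only the undifferentiated principal coefficients of $L_1,L_2$. Freeze them at $p$ and substitute $c_i=e^{z\cdot y}\hat c_i$. This defines a polynomial matrix $\mathsf{S}(z)$. The equation $\mathsf{S}(z)\hat c=0$ says that, for some polynomial matrix $\hat\cN'$ and all $\xi$,
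\begin{equation}\label{symbol}
L_2^0(\eta)\hat\cN(\xi)+\hat h_\lambda\eta\xi^T+\hat h_\mu\big((\eta\cdot\xi)I+\xi\eta^T\big)+\hat h_qI=\hat\cN'(\xi)L_1^0(\xi).
\end{equation}
Here $\eta=\xi+z$ and $L_j^0(\xi)=\mu_j(\xi\cdot\xi)I+(\lambda_j+\mu_j)\xi\xi^T$, where $\lambda_j,\mu_j$ are the Lam\'e parameters of $\m^j$ at $p$. We put $\kappa_j=\lambda_j+2\mu_j$.

\emph{Step 2: $\mathsf{S}(z)$ is injective for every complex $z\neq0$.} Choose a complex vector $\theta$ with $\theta\cdot\theta=0$ and $\theta\cdot z=1$. For $\xi=\tau\theta$ we have $L_1^0(\xi)\theta=0$, $\eta\cdot\theta=1$ and $\eta\cdot\eta=2(\tau-\tau_0)$, where $\tau_0=-z\cdot z/2$. Apply \eqref{symbol} to $\theta$. With $w(\tau)=\hat\cN(\tau\theta)\theta$, we get
\begin{equation}\label{shear}
\mu_2(\eta\cdot\eta)w+(\lambda_2+\mu_2)(\eta\cdot w)\eta+(2\hat h_\mu\tau+\hat h_q)\theta=0 .
\end{equation}
At $\tau=\tau_0$, the scalar product with $\eta$ gives $2\hat h_\mu\tau_0+\hat h_q=0$. The scalar product with $\theta$ gives $\eta\cdot w=0$ there, because $\lambda_2+\mu_2\neq0$. For general $\tau$, the scalar product with $\eta$ now reads
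\[
2(\tau-\tau_0)(\kappa_2\,\eta\cdot w+\hat h_\mu)=0 .
\]
The last factor is a polynomial in $\tau$, so it vanishes at $\tau_0$ too. Hence $\hat h_\mu=\hat h_q=0$.

Multiplying \eqref{symbol} by the two inverses, we now obtain
\[
\hat\cN L_1^0(\xi)^{-1}+\frac{\hat h_\lambda\,\eta\xi^T}{\kappa_1\kappa_2(\xi\cdot\xi)(\eta\cdot\eta)}=L_2^0(\eta)^{-1}\hat\cN' .
\]
The denominator of the first term is a power of $\xi\cdot\xi$, and that of the last term is a power of $\eta\cdot\eta$. These two polynomials in $\xi$ are irreducible and not proportional. It follows that $Q_1=(\xi\cdot\xi)\hat\cN L_1^0(\xi)^{-1}$ and $Q_2=(\eta\cdot\eta)L_2^0(\eta)^{-1}\hat\cN'$ are polynomials, and
\[
\hat h_\lambda\,\eta\xi^T=\kappa_1\kappa_2\big((\xi\cdot\xi)Q_2-(\eta\cdot\eta)Q_1\big).
\]
Take $\xi=\tau_0\theta$ if $z\cdot z\neq0$, and $\xi=z$ otherwise. Then $\xi$ and $\eta$ are nonzero null vectors, so $\hat h_\lambda=0$. The same argument with denominators now shows that $\hat\cN L_1^0(\xi)^{-1}$ is a polynomial. Since $\hat\cN$ has degree at most one in $\xi_n$, it is zero.

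\emph{Step 3: prolongation.} This step is classical; compare \cite{Sm}. The maximal minors of $\mathsf{S}(z)$ have no common zero other than $z=0$. By the Nullstellensatz and Cramer's rule, for all large $|\gamma|$ the $i$th unit row times $z^\gamma$ is a polynomial combination of the rows of $\mathsf{S}(z)$. We may keep only the part of this relation that is homogeneous for the weights.

Fix a large integer $w_0$, and apply the corresponding constant coefficient operators to our equations. For each derivative $\partial^\gamma c_i$ of weight $w_0$ we obtain an equation of weight at most $w_0$, whose part of weight $w_0$ at $p$ is just $\partial^\gamma c_i$. Near $p$ these equations can be solved for all derivatives of weight $w_0$. The vector $\mathbf{c}$ of all derivatives of smaller weight therefore satisfies
\[
\partial_j\mathbf{c}=\mathbf{A}_j(y)\mathbf{c},\qquad j=1,\dots,n,
\]
on a ball about $p$, with smooth matrices $\mathbf{A}_j$. A distribution solving this system is smooth. As $\mathbf{c}$ vanishes on an open subset of the ball, uniqueness for ordinary differential equations along segments gives $\mathbf{c}=0$.
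\end{proof}

\section{Proof of the main result}

We work in $\Omega_0$, with $\h$ as in Theorem \ref{complete}. For an open set $W\subset\Omega_0$ put
\[
\cS_j(W)=\{u\in H^1_0(\Omega_0)\mid\cB_{\m^j}(u,\phi)=0\text{ for all }\phi\in H^1_0(\Omega_0)\text{ with }\phi|_W=0\}.
\]
This space does not depend on the values of $\m^j$ in $W$. By Lemma \ref{invert} and the Hahn--Banach theorem, it is the closure of $G_jC_c^\infty(W)$. We call $W$ \emph{transparent} if
\[
\h=0\text{ in }W\qquad\text{and}\qquad\cB_\h=0\text{ on }\cS_1(W)\times\cS_2(W).
\]

\subsection{Enlarging a transparent set}

\begin{proposition}\label{enlarge}
A nonempty transparent set $W\neq\Omega_0$ is contained in a strictly larger one.
\end{proposition}

\begin{proof}
We replace the two triples by their modifications \eqref{modify}. This does not affect the transparency of $W$ or of any larger set. They are now smooth in a ball $U$ centered on $\partial W$. The largest ball in $W$ about a point close to the center of $U$ is a ball $B_*\subset W$ with $\bar B_*\subset U$ that touches $\partial W$ at some point $p$. We first show that $\h=0$ near $p$.

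\emph{Step 1: a mixed kernel.} In Schwartz kernels, $x$ is the source variable and $y$ the observation variable. On $U\times U$, the kernel $G_1(x,y)$ differs from that of a pseudodifferential parametrix by a smooth function. Off the diagonal it is therefore smooth and solves $L_1$ in each variable, and all its derivatives have finite order on $U$.

Let $V$ be the kernel of $-G_2L_\h G_1$ on $B_*\times U$. By transparency it vanishes on $B_*\times B_*$. We may thus extend it by zero to $U\times B_*$. On the set $\cX$ of Theorem \ref{kernel} the resulting distribution satisfies
\begin{equation}\label{Veq}
L_1^xV=0,\qquad L_2^yV=-L_\h^yG_1 .
\end{equation}
Indeed, for $f\in C_c^\infty(B_*)$ we have $G_2L_\h G_1L_1f=G_2L_\h f=0$, which is the first equation for $x\in B_*$. The second holds there because $L_2G_2=I$. For $y\in B_*$ all terms vanish.

\emph{Step 2: removing the roughness of $\h$.} By \eqref{reduction}, $\cL_{\m^2}^yJ^yV=\mathsf{E}_0^yG_1$, where $\mathsf{E}_0=-RL_\h$ and $R$ is associated with $\m^2$. The differential operator $\mathsf{E}_0$ has coefficients in $H^{-2}_{loc}$ that are smooth in $B_*$.

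If $e_\gamma\in H^\sigma_{loc}$ and $\Delta c_\gamma=e_\gamma$, then $\sum e_\gamma\partial^\gamma-\cL_{\m^2}\circ\sum c_\gamma\partial^\gamma$ has coefficients in $H^{\sigma+1}_{loc}$. We repeat this correction finitely often, replacing $U$ by a smaller ball about $p$. We obtain a differential operator $T$, with distribution coefficients that are smooth in $B_*$, such that $\mathsf{E}=\mathsf{E}_0-\cL_{\m^2}T$ has $C^3$ coefficients.

Let $m_0$ be the order of $\mathsf{E}$. On $\cX$ define
\[
K_0=\Big(J^yV-T^yG_1,\ (\partial_y^\gamma J^yG_1)_{|\gamma|\leq m_0}\Big),\qquad K=J^xK_0 .
\]
The equations
\[
\cL^y_{\m^2}(J^yV-T^yG_1)=\mathsf{E}^yG_1,\qquad\partial_y^\gamma\cL^y_{\m^1}J^yG_1=0\quad(|\gamma|\leq m_0)
\]
form a system $\cM K_0=0$ of Laplace type in $y$. Also $L_1^xK_0=0$, so $\cL^x_{\m^1}K=0$. The first block of $K$ is $C^4$, since the smooth elliptic operator $\cL^x_{\m^1}+\cL^y_{\m^2}$ maps it to a $C^3$ function. On $U\cap B_*$ the function $K$ has finite order, because $V=0$ there.

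Theorem \ref{kernel} extends $K$, and so its submatrix $K_0$, to $(B\times B)^{\neq}$ with finite order, where $B$ is a ball about $p$. The blocks $J^x\partial_y^\gamma J^yG_1$ solve a closed subsystem, so by unique continuation they keep their form. Let $V'$ be the leading $n\times n$ block of $K_0$, let $T'$ consist of the first $n$ rows of $T$, and extend $V$ by
\[
V=V'+(T')^yG_1 .
\]

Equations \eqref{Veq} persist on $(B\times B)^{\neq}$. First, for fixed $x$ the function $L_1^xK_0$ solves $\cM$ in $B\setminus\{x\}$ and vanishes in $B\cap B_*$, so it is zero. Second, $L_2^yV+L_\h^yG_1$ is annihilated by $L_1^x$ and vanishes for $x\in B_*$. We test it in $y$ with a function supported in a small ball, and use unique continuation in $x$ outside that ball.

\emph{Step 3: a differential operator.} Let $L_1u=0$ in an open subset of $B$. For a cutoff $\chi$ supported in that subset and equal to one near $y$, put
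\[
v'(y)=\int L_1(\chi u)(x)\cdot V'(x,y)\,dx .
\]
As $L_1^xV'=0$ off the diagonal, this does not depend on $\chi$, and $v'$ is continuous. The same integral with $G_1$ in place of $V'$ equals $u(y)$. With $V$ in place of $V'$ it therefore gives the distribution $v=v'+T'u$. By \eqref{Veq} and the definition of $V$,
\begin{equation}\label{veq}
L_2v=-L_\h u,\qquad v=0\text{ in }B_* .
\end{equation}

Near $p$ we have $|V'|\leq C|x-y|^{-m}$ for an integer $m$. If the $m$-jet of $u$ vanishes at $y$, a cutoff at scale $r$ gives $|v'(y)|\leq Cr^{n-1}$, and so $v'(y)=0$. Thus $v'(y)$ is a linear function of the reduced $m$-jet of $u$ at $y$. By Lemma \ref{jets} its coefficients are continuous in $y$. Hence, near $p$, we have $v=\cN u$ for one reduced differential operator $\cN$ with distribution coefficients and all local solutions $u$.

Apply \eqref{veq} to the solutions of Lemma \ref{jets}, with jets of sufficiently high order. It follows that, near $p$, the coefficients of $\cN$ vanish in $B_*$ and the reduced part of $L_2\cN+L_\h$ is zero. Proposition \ref{rigid} gives $\h=0$ on a ball about $p$, which we again call $B$.

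\emph{Step 4: $W\cup B$ is transparent.} Let $u_1\in\cS_1(W)$ and $v=G_2L_\h u_1$. For test functions $g$ we have $\int v\cdot g=-\cB_\h(u_1,G_2g)$, so $v=0$ in $W$. Since $L_2v=0$ in $B$, also $v=0$ in $B$. Thus $\cB_\h$ vanishes on $\cS_1(W)\times\cS_2(W\cup B)$. The same argument applied to $G_1L_\h u_2$, with $u_2\in\cS_2(W\cup B)$, enlarges the first factor. Finally $p\in B\setminus W$.
\end{proof}

\subsection{Completeness and uniqueness}

\begin{proof}[Proof of Theorem \ref{complete}]
Elements of $\cS_j(D_0)$ restrict to elements of $\cS^\Sigma_{\m^j}$, so $D_0$ is transparent. The union of a chain of transparent sets is transparent, because two test functions on the union are supported in a single member. By Zorn's lemma there is a maximal transparent set containing $D_0$. By Proposition \ref{enlarge} it is $\Omega_0$, and so $\h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniq}]
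By \eqref{ales}, Theorem \ref{complete} applies to $\h=\m^1-\m^2$.
\end{proof}

\subsection{Lipschitz stability}

We use a compactness argument of the kind found in \cite{BV,Ha,AS}.

\begin{proof}[Proof of Theorem \ref{stab}]
Suppose that no $C$ and $M$ exist. By \eqref{ales} there are pairs $\m^1_i\neq\m^2_i$, satisfying the hypotheses, such that
\begin{equation}\label{contra}
|\cB_{\h_i}(u^1_{i,a},u^2_{i,b})|\leq\frac1i\quad\text{for }a,b\leq i,\qquad
\h_i=\frac{\m^1_i-\m^2_i}{\|\m^1_i-\m^2_i\|_{L^\infty(\Omega)}} .
\end{equation}
Here $u^j_{i,a}$ is the solution in the medium $\m^j_i$ with trace $f_a$.

We claim that, along a subsequence, $\m^j_i\to\m^j$ and $\h_i\to\h$ boundedly and almost everywhere, where $\m^1,\m^2$ satisfy Assumption \ref{A2} and $\h\neq0$. In case (a) this is clear. In case (b) the pieces satisfy a uniform cone condition. A bounded sequence of such open sets has a subsequence whose characteristic functions converge in $L^1$ to that of an open set with the same cone condition, which is of Lipschitz class \cite[Theorems 2.4.7 and 2.4.10]{HP}. The limits of the pieces therefore form a partition. Every piece contains a ball of fixed radius, so the supremum of a polynomial of degree at most $d_0$ over a piece is uniformly comparable to the size of its coefficients. We may thus assume that all the polynomials converge, and those of $\h_i$ do not all tend to zero. This proves the claim.

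By dominated convergence, $L_{\m^j_i}u\to L_{\m^j}u$ in $H^{-1}(\Omega)$ for each $u\in H^1(\Omega)$. So the limits satisfy Assumption \ref{A3}. Let $u^j_a$ be the solution in the medium $\m^j$ with trace $f_a$. Then
\[
\|u^j_{i,a}-u^j_a\|_{H^1(\Omega)}\leq E\|L_{\m^j_i}u^j_a\|_{H^{-1}(\Omega)}\to0 .
\]
Passing to the limit in \eqref{contra}, we get $\cB_\h(u^1_a,u^2_b)=0$ for all $a,b$. The $u^j_a$ span a dense subspace of $\cS^\Sigma_{\m^j}$. Theorem \ref{complete} gives $\h=0$, a contradiction.
\end{proof}

\section{Remarks on two reduced problems and on the hypotheses}

\begin{enumerate}[(i)]
\item \textbf{The static problem.} Taking $q=0$ in Theorems \ref{uniq} and \ref{stab}, we see that piecewise smooth Lam\'e parameters are determined by the static local Dirichlet-to-Neumann map. Lipschitz stability in the setting of \cite{BFV,BFMRV} holds for arbitrary Lipschitz interfaces.
\item \textbf{The linearized problem.} By \eqref{ales}, the derivative of $\m\mapsto\Lambda^\Sigma_\m$ in the direction $\h$ is the form $\cB_\h$ on $\cS^\Sigma_\m\times\cS^\Sigma_\m$. By Theorem \ref{complete}, it is injective on all of $L^\infty(\Omega)^3$ at every nonresonant piecewise smooth medium. For harmonic functions the corresponding density theorem is in \cite{DKSU}.
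\end{enumerate}

For the scalar equation $\dv(\gamma\nabla u)+qu=0$, one frequency does not determine smooth $\gamma$ and $q$ together \cite{AL}. The elastic system differs through the term containing $\lambda+\mu$ in \eqref{shear}.

The constant in Theorem \ref{stab} comes from compactness. It is not explicit and, unlike the constant in \cite{BdHFVZ}, it may depend on $\Omega$ and $\Sigma$ themselves. The estimate compares media on a common partition; for unknown interfaces we prove uniqueness only. Finally, we assume $C^\infty$ regularity on each piece, whereas finitely many derivatives suffice for the full data theorem of \cite{DDDZ}.

\end{document}
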